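\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\kk}{\Bbbk}
\nc{\KK}{\mathbb{K}}
\nc{\OO}{\mathbb{O}}
\nc{\DD}{\mathbb{D}}
\nc{\bbA}{\mathbb{A}}
\nc{\Dmod}{\mathfrak{D}}
\nc{\Bun}{\on{Bun}}
\nc{\Gr}{\on{Gr}}
\nc{\Fl}{\on{Fl}}
\nc{\Av}{\mathsf{Av}}
\nc{\CT}{\on{CT}}
\nc{\Ss}{\on{SS}}
\nc{\Lie}{\on{Lie}}
\nc{\gr}{\on{gr}}
\nc{\irr}{\mathit{irr}}
\nc{\ad}{\mathrm{ad}}
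\nc{\g}{\mathfrak{g}}
\nc{\A}{\mathcal{A}}
\nc{\B}{\mathcal{B}}
\nc{\D}{\mathcal{D}}
\nc{\E}{\mathcal{E}}
\nc{\F}{\mathcal{F}}
\nc{\G}{\mathcal{G}}
\nc{\M}{\mathcal{M}}
\nc{\N}{\mathcal{N}}
\nc{\W}{\mathcal{W}}
\nc{\cH}{\mathcal{H}}
\nc{\cO}{\mathcal{O}}
\nc{\cP}{\mathcal{P}}
\nc{\unitat}{\mathbf{1}^{\mathit{at}}}
\nc{\tbox}{\mathbin{\widetilde{\boxtimes}}}

\begin{document}

\title{On the ramified geometric Ramanujan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric Ramanujan conjecture with arbitrary ramification: a cuspidal D-module on the stack of $G$-bundles with any level structure is tempered at every point of the curve. At ramified points, temperedness is defined by Beraldo's t-structure criterion. We then show that a D-module on this stack is anti-tempered at an unramified point if and only if its singular support consists of irregular Higgs fields. No holonomicity or nilpotency is assumed, so this confirms an expectation of F{\ae}rgeman and Raskin already in the absence of level structure. As consequences, temperedness does not depend on the choice of an unramified point, and nonzero cuspidal objects have Whittaker models at all unramified and tamely ramified points. The existence of Whittaker models at wildly ramified points is left open.
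\end{abstract}

\maketitle

\section{Introduction}

\ssec{Cuspidal and tempered D-modules with level structure}

Let $\kk$ be an algebraically closed field of characteristic zero, $X$ a smooth connected projective curve over $\kk$, and $G$ a connected reductive group. Given an effective divisor $D=\sum m_x x$, let $\Bun_{G,D}$ be the stack of $G$-bundles on $X$ trivialized along $D$, and let $\Dmod(\Bun_{G,D})$ be its DG category of D-modules. We call a point $x$ \emph{unramified}, \emph{tame} or \emph{wild} according to whether $m_x=0$, $m_x=1$ or $m_x\geq 2$.

For $D=0$, Beraldo \cite{Ber} proved that cuspidal D-modules are tempered. In this paper we remove the restriction on $D$, and we describe temperedness in terms of singular support.

\sssec{}

A parabolic $P\subseteq G$ with Levi quotient $M$ gives a correspondence
$$
\Bun_{G,D}\xleftarrow{\;p\;}\Bun_{P,D}\times G(\cO_D)\xrightarrow{\;q\;}\Bun_{M,D}\times G(\cO_D),
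$$
where $p$ induces the bundle to $G$ and changes its trivialization by the second factor. Put $\CT_P:=q_*p^!$. An object is \emph{cuspidal} if it is killed by $\CT_P$ for all $P\neq G$.

\sssec{}

Let $\OO\subset\KK$ be the completed local ring at $x$ and its fraction field. Let $K_x\subseteq G(\OO)$ be the congruence subgroup of level $m_x$. The Hecke category
$$
\cH_x:=\Dmod(G(\KK)/K_x)^{K_x}
$$
acts on $\Dmod(\Bun_{G,D})$ by convolution, and it inherits a t-structure from the ind-scheme $G(\KK)/K_x$. An object of $\cH_x$ is \emph{infinitely connective} if it lies in degrees $\leq -n$ for every $n$. When $G$ is not abelian, the dualizing sheaf is a nonzero example \cite{Ber-omega}.

\begin{defn}\label{def:temp}
An object $\F\in\Dmod(\Bun_{G,D})$ is \emph{tempered at $x$} if $\A\star\F\simeq 0$ for every infinitely connective $\A\in\cH_x$.
\end{defn}

At an unramified point this is the notion of Arinkin and Gaitsgory \cite{AG}, by a theorem of \cite{Ber}. At a ramified point we adopt it as the definition.

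\begin{mainthm}\label{thm:A}
For any $G$ and any $D$, every cuspidal object of $\Dmod(\Bun_{G,D})$ is tempered at every point of $X$.
\end{mainthm}

\ssec{Star-extensions}

As in the unramified case, cuspidality enters only through a support condition. Call an object \emph{$*$-generated} if it belongs to the cocomplete subcategory generated by $*$-extensions from quasi-compact open substacks. Cuspidal objects are $*$-generated (Lemma \ref{lem:cusp}), so Theorem \ref{thm:A} follows from:

\begin{mainthm}\label{thm:B}
Every $*$-generated object of $\Dmod(\Bun_{G,D})$ is tempered at every point of $X$.
\end{mainthm}

\ssec{Singular support and Whittaker models}

Definition \ref{def:temp} involves one point at a time. Our next result compares different points, and relates temperedness to the existence of Whittaker models.

\sssec{}

A covector on $\Bun_{G,D}$ is a Higgs field with poles bounded by $D$. We call it \emph{irregular} if, at the generic point of $X$, its centralizer has dimension greater than the rank of $G$. This is a closed condition. We call a D-module \emph{irregular} if all covectors in its singular support are irregular; the word never refers to irregular singularities in this paper. Such objects form a full subcategory $\Dmod(\Bun_{G,D})_{\irr}$.

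\sssec{}

Let $I\subset G(\OO)$ be the Iwahori subgroup attached to a Borel $B=TN$, and $I^+$ its pro-unipotent radical. Let $\psi_0:I^+\to N\to\mathbb{G}_a$ be a nondegenerate character. An \emph{Iwahori--Whittaker datum} at $x$ is a conjugate $(J,\psi)$ of $(I^+,\psi_0)$ under $G_{\ad}(\KK)$. It defines an averaging functor $\Av^{J,\psi}$.

Let $x$ be unramified or tame. We say that $\F$ is \emph{generic at $x$} if $\Av^{J,\psi}(\F)\neq 0$ for some datum defined over some algebraically closed extension of $\kk$. By \cite[Section 2]{Ras}, the $G(\KK)$-category generated by $\F$ then has a nonzero Whittaker model.

\begin{mainthm}\label{thm:C}
Let $D$ be arbitrary, let $y$ be an unramified point, and let $x$ be an unramified or tame point. For any $\F\in\Dmod(\Bun_{G,D})$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\F$ is anti-tempered at $y$, that is, right orthogonal to all objects tempered at $y$;
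\item[(b)] $\F$ is irregular;
\item[(c)] $\F$ is not generic at $x$.
\end{enumerate}
\end{mainthm}

Here $\F$ need not be holonomic or cohomologically bounded, and $D$ may have wild points.

\begin{maincor}\label{cor:D}
Let $D$ be arbitrary.
\begin{enumerate}
\item The objects tempered at an unramified point form the left orthogonal of $\Dmod(\Bun_{G,D})_{\irr}$. In particular, this subcategory does not depend on the point.
\item Let $\F$ be a nonzero $*$-generated object, for instance a nonzero cuspidal one. Then its singular support contains a generically regular Higgs field, and $\F$ is generic at every unramified or tame point.
\end{enumerate}
\end{maincor}

\begin{rem}
For $D=0$, the geometric Langlands equivalence \cite{GLC} identifies the tempered subcategory with $\on{QCoh}(\on{LS}_{\check G})$. Theorem \ref{thm:C} therefore presents $\on{QCoh}(\on{LS}_{\check G})$ as the quotient $\Dmod(\Bun_G)/\Dmod(\Bun_G)_{\irr}$.
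\end{rem}

\ssec{Relation to other work}

\sssec{}

For $D=0$, Theorems \ref{thm:A} and \ref{thm:B} are due to Beraldo. We follow his idea of exploiting the ind-affineness of the global Hecke stack. Our version of the estimate does not use uniformization, and it applies to any level.

\sssec{}

For $D=0$, F{\ae}rgeman and Raskin \cite{FR} proved (a)$\Leftrightarrow$(b) for objects with nilpotent singular support. They also report (b)$\Rightarrow$(a) for all D-modules, as a consequence of their main results. The converse without nilpotency is stated as an expectation in \cite{FR} and in \cite{DF}. Independence of the point for $D=0$ was proved in \cite{FR-indep}, using the spectral action. A spectral action with tame level is constructed in \cite{Fae}, but we do not use any.

\sssec{}

The closest result to Theorem \ref{thm:C} is due to Taylor \cite{Tay}, who works with weakly constructible Betti sheaves and allows integer coefficients. He describes the kernel of Iwahori--Whittaker averaging microlocally. Using the global nilpotent cone, he extends the theorem of \cite{FR} to automorphic sheaves with tame ramification. He also shows that vanishing of Whittaker averages at unramified points implies vanishing at tame ones. Theorem \ref{thm:C} covers arbitrary D-modules and arbitrary divisors.

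\sssec{}

Several ideas in our proof come from these papers. The reduction to the finite flag variety is from \cite{FR}. The choice of a minimal stratum adapts a device of \cite{FR} and \cite{Bog}. Lower bounds for singular support at isolated points appear in \cite{AGKRRV} and \cite{Tay}. The new points are to make these arguments work without holonomicity, and to observe that a minimal stratum gives isolated points automatically: the relevant set is both projective and affine.

\ssec{What remains open}

One would like Corollary \ref{cor:D}(2) at wild points too, with $J$ replaced by the deeper subgroups of \cite{Ras}. We do not prove this. Our argument uses the projectivity of Schubert varieties in the affine flag variety, and we have no substitute at deeper level. At wild points we thus obtain temperedness only in the sense of Definition \ref{def:temp}. We also do not show that this definition at a ramified point agrees, for all objects, with temperedness at unramified points. Finally, we do not treat global Whittaker coefficients.

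\ssec{Structure of the paper}

Section \ref{sec:temp} recalls the facts we need on Hecke actions. Section \ref{sec:star} proves Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{sec:ss} contains two general results on singular support. Section \ref{sec:proofC} deduces Theorem \ref{thm:C} and Corollary \ref{cor:D}.

\ssec{Notations}

We index t-structures cohomologically. A \emph{module} is an object of the heart. For a complex $\F$, we let $\Ss(\F)$ be the union of the characteristic varieties of the coherent submodules of all $H^i(\F)$. On stacks it is computed on smooth charts, and it need not be closed. For a smooth map $a$, we write $a^*$ for the t-exact shift of $a^!$. We identify $\g$ with $\g^*$ by an invariant form.

A \emph{geometric point} is a point with values in an algebraically closed extension of $\kk$; we extend scalars without comment. We often use that a complex of modules over a regular Noetherian ring is zero if its derived fibers at all geometric points are zero.

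\section{Tempered and anti-tempered objects}\label{sec:temp}

\ssec{Level structures}

\sssec{}

Fix a point $x$ and a coordinate $t$ at $x$. Let $\Bun_\infty$ classify $G$-bundles trivialized along $D-m_xx$ and on the formal disc at $x$. The group $G(\KK)$ acts on it on the right. By a \emph{level} we mean a connected subgroup scheme $K\subset G(\KK)$ containing a congruence subgroup with finite codimension. Then $\Bun_K:=\Bun_\infty/K$ is a smooth algebraic stack, and $\Bun_{K_x}=\Bun_{G,D}$. Any smooth chart of $\Bun_K$ lifts to $\Bun_\infty$ \'etale locally.

\sssec{}

A \emph{Higgs field} on $\E\in\Bun_\infty$ will mean a section $\xi$ of $\g_\E\otimes\Omega_X(D)$ over $X-x$. Its expansion $\xi_x\in\g(\!(t)\!)dt$ is a functional on $\g(\!(t)\!)$, by the residue pairing. The cotangent space of $\Bun_K$ at $\E$ consists of the Higgs fields for which $\xi_x$ vanishes on $\Lie K$. The value of $\xi$ on the tangent vector defined by $w\in\g(\!(t)\!)$ is $\xi_x(w)$.

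The bundles $\E$ and $\E g$ agree over $X-x$, so they have the same Higgs fields. Translation and change of level act on covectors without changing the underlying Higgs field. In particular, they preserve irregularity.

\sssec{}

Let $\A\in\Dmod(G(\KK)/K)$ and $\F\in\Dmod(\Bun_K)$. Denote by $a:\Bun_\infty\times G(\KK)/K\to\Bun_K$ the action map. Then $\A\star\F$ is the pushforward to $\Bun_\infty$ of $\A\otimes^! a^!\F$. Pushforwards from ind-schemes are the continuous ones, defined on closed subschemes of finite type.

Let $J$ be a pro-unipotent level and $\phi$ a character of $J$. The $*$-averaging $\Av^{J,\phi}(\F)$ is zero unless $\phi$ is trivial on $J\cap K$. In that case it is, up to a shift, the convolution of $\F$ with the exponential D-module of $\phi$ on the affine space $J/(J\cap K)$. The sign of $\phi$ will never matter.

\ssec{Unramified points}

\sssec{}\label{sssec:recall}

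Suppose that $x$ is unramified, so that $\cH_x$ is the spherical category. We use three known facts.
\begin{enumerate}
\item There is an idempotent algebra $\unitat\in\cH_x$, and it is infinitely connective. An object $\F$ is anti-tempered if and only if $\F\to\unitat\star\F$ is an isomorphism. The tempered objects are those killed by $\unitat$, and they form the left orthogonal of the anti-tempered ones. See \cite[Sections 2.3--2.4]{Ber}.
\item For one particular Iwahori--Whittaker datum, the anti-tempered objects form the kernel of $\Av^{J,\psi}$. This is \cite[Lemma 4.2.0.1]{FR}, combined with the comparison of Whittaker and Iwahori--Whittaker averaging in \cite[Section 2]{Ras}.
\item Every object of $\Dmod(\Gr_{G_{\ad}})^{I^+,\psi_0}$ is a direct sum of shifts of modules. Indeed, the orbits supporting such objects are affine spaces, and the extensions from them are clean. See \cite[Section 2.2]{ABBGM}.
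\end{enumerate}

\begin{lem}\label{lem:unr}
At an unramified point, an object is anti-tempered if and only if it is not generic.
\end{lem}

\begin{proof}
A non-generic object is anti-tempered by (2). Conversely, let $\F\simeq\unitat\star\F$ and let $(J,\psi)$ be any datum. Then
$$
\Av^{J,\psi}(\F)\simeq\Av^{J,\psi}(\unitat)\star\F .
$$
On spherical objects, $\Av^{J,\psi}$ is either zero or an integration over the fixed affine space $J/(J\cap G(\OO))$. So it is right t-exact up to a shift, and $\Av^{J,\psi}(\unitat)$ is an infinitely connective object of $\Dmod(\Gr_G)^{J,\psi}$.

Each reduced component of $\Gr_G$ maps isomorphically to one of $\Gr_{G_{\ad}}$, and $(J,\psi)$ is conjugate to $(I^+,\psi_0)$ under $G_{\ad}(\KK)$. Hence (3) gives $\Av^{J,\psi}(\unitat)\simeq 0$.
\end{proof}

\ssec{Tame points}

Suppose that $x$ is tame, so that $G=G(\OO)/K_x$ acts on $\Bun_{G,D}$. For $\chi\in\mathfrak t^*$, let $\Av^{B,\chi}$ be convolution with the corresponding rank one character D-module on $B$. The next lemma is a form of the highest weight principle of \cite{BZGO}.

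\begin{lem}\label{lem:hw}
Let $\Psi$ be a continuous functor from $\Dmod(\Bun_{G,D})$ to D-modules on some algebraic stack.
\begin{enumerate}
\item If $\Psi(g\F)\simeq 0$ for all geometric points $g$ of $G$, then $\Psi(\A\star\F)\simeq0$ for all $\A\in\Dmod(G)$.
\item If $\Psi\big(g\,\Av^{B,\chi}(g^{-1}\F)\big)\simeq 0$ for all geometric points $(g,\chi)$ of $G\times\mathfrak t^*$, then $\Psi(\F)\simeq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
The objects $\Psi(g\F)$ are the fibers of a family over $G$. In case (1) this family vanishes, and $\Psi(\A\star\F)$ is obtained by pairing it with $\A$.

For (2), fix $g$ and consider the family $\Psi\big(g\tau\,\Av^N(g^{-1}\F)\big)$ over $\tau\in T$. View it as a complex of $\on{Sym}(\mathfrak t)$-modules through the invariant vector fields. Up to shifts, its fibers are the objects in the hypothesis, so it is zero. Taking $\tau=1$, we get $\Psi(\Av^{gNg^{-1}}\F)\simeq 0$.

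The latter objects are the fibers of a family over $G/B$, which therefore vanishes. Its de Rham cohomology is $\Psi(\on{Spr}\star\F)$, where $\on{Spr}$ is the Springer sheaf on the unipotent variety of $G$. Since a shift of $\delta_1$ is a direct summand of $\on{Spr}$, we are done.
\end{proof}

\section{Star-extensions}\label{sec:star}

\ssec{The support of cuspidal objects}

The following argument is that of \cite[Appendix B]{DG-CT}, with the level taken into account.

\begin{lem}\label{lem:cusp}
Every cuspidal object is $*$-generated.
\end{lem}

\begin{proof}
Put $c=\max(0,\,2g_X-2+\deg D)$. Each component of $\Bun_G$ has finitely many Harder--Narasimhan strata whose type $\nu$ satisfies $\langle\alpha_i,\nu\rangle\leq c$ for all simple roots $\alpha_i$. Choose an open substack containing these strata and quasi-compact in each component. Let $U$ be its preimage in $\Bun_{G,D}$.

Let $\F$ be cuspidal. It suffices to show that its $!$-fiber vanishes at every geometric point $\E$ outside $U$. For then $\F$ is $*$-extended from $U$, and it is the direct sum of its restrictions to the components.

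The type $\nu$ of $\E$ satisfies $\langle\alpha_i,\nu\rangle>c$ for some $i$. Let $P$ be the maximal parabolic attached to $i$. The Harder--Narasimhan reduction induces a reduction to $P$, and so $\E=p(\E_P,g)$ for some $\E_P\in\Bun_{P,D}$ and $g\in G(\cO_D)$.

Let $E$ be the vector bundle associated with $\E_P$ and an irreducible subquotient of the nilradical of $\Lie P$. Its Harder--Narasimhan slopes have the form $\langle\alpha,\nu\rangle$, with $\alpha$ a root in this nilradical. They exceed $c$, so $H^1(X,E(-D))=0$. It follows that the fiber of $q$ through $(\E_P,g)$ is the classifying stack of a unipotent group. By base change, the fiber of $\F$ at $\E$ is a shift of the fiber of $\CT_P(\F)$ at $q(\E_P,g)$, which is zero.
\end{proof}

\ssec{Proof of Theorem \ref{thm:B}}

\sssec{}

Fix $x$ and write $K=K_x$. Let $j:U\hookrightarrow\Bun_K$ be a quasi-compact open substack, let $\M\in\Dmod(U)$, and let $\A\in\cH_x$ be infinitely connective. By continuity, it is enough to show that $\A\star j_*\M\simeq0$. We check this after pullback to a smooth affine scheme $S$ mapping to $\Bun_\infty$.

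Put $\mathcal Z:=(S\times G(\KK)/K)\times_{\Bun_K}U$, with its two maps
$$
G(\KK)/K\xleftarrow{\;r\;}\mathcal Z\xrightarrow{\;h\;}S\times U .
$$
By base change and the projection formula, the pullback of $\A\star j_*\M$ to $S$ is the renormalized pushforward \cite{DG-fin} of $h_*r^!\A\otimes^!\M$ along $S\times U\to S$. So it suffices to prove that $h_*r^!\A\simeq 0$.

\sssec{}

Let $V\to U$ be a smooth cover by an affine scheme. For a closed subscheme of finite type $Z\subset G(\KK)/K$, put
$$
Z_V:=(S\times Z)\times_{\Bun_K}V .
$$

\begin{lem}
The scheme $Z_V$ is affine, and it is smooth over $Z$.
\end{lem}

\begin{proof}
The map $Z_V\to S\times Z$ is a base change of $V\to\Bun_K$, and $S$ is smooth. This gives the second claim.

A point of $Z_V$ is a triple $(s,v,\alpha)$, where $\alpha:\E_s\to\E_v$ is an isomorphism over $X-x$ that respects the level structures there. Together with the level structures at $x$, the isomorphism $\alpha$ defines a point of $G(\KK)/K$. This point is required to lie in $Z$.

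Choose a faithful representation of $G$, with associated vector bundles $E_s$ and $E_v$. As $Z$ is of finite type, the poles of $\alpha$ and $\alpha^{-1}$ at $x$ have order at most some fixed $n$. Pairs of maps $E_s\to E_v(nx)$ and $E_v\to E_s(nx)$ are represented by a scheme affine over $S\times V$. The remaining conditions on such a pair are closed: the maps are mutually inverse, they come from an isomorphism of $G$-bundles respecting the level, and the resulting point lies in $Z$. Hence $Z_V$ is affine.
\end{proof}

\sssec{}

Consider the continuous functor
$$
\Dmod(G(\KK)/K)\longrightarrow\Dmod(S\times V),\qquad \A\mapsto(h_*r^!\A)|_{S\times V}.
$$
On $\Dmod(Z)$, it is the $!$-pullback along the smooth map $Z_V\to Z$ followed by the pushforward along the affine map $Z_V\to S\times V$. Both are right t-exact. The connective part of $\Dmod(G(\KK)/K)$ is generated by the connective parts of the categories $\Dmod(Z)$. So the whole functor is right t-exact.

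It therefore sends our $\A$ to an infinitely connective complex on the scheme $S\times V$, and such a complex is zero. This proves Theorem \ref{thm:B}. Theorem \ref{thm:A} follows by Lemma \ref{lem:cusp}. \qed

\section{Two results on singular support}\label{sec:ss}

\ssec{The defect of a module}

\sssec{}

Let $Y$ be a smooth connected variety. The \emph{defect} of a closed subset $\Lambda\subseteq T^*Y$ is $\dim\Lambda-\dim Y$. For a coherent module $\M$, possibly twisted, let $\delta(\M)$ be the defect of $\Ss(\M)$.

Let $W$ be a smooth connected affine variety and $F$ a smooth connected projective variety. We write $\pi:W\times F\to W$ for the projection, and
$$
T^*(W\times F)\xleftarrow{\;\rho\;}T^*W\times F\xrightarrow{\;\varpi\;}T^*W
$$
for the associated correspondence.

\sssec{}

We use the following standard facts, for which see \cite{Gab,Kas,Lau}.
\begin{enumerate}
\item[(F1)] The components of $\Ss(\M)$ are coisotropic.
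\item[(F2)] The Verdier dual $\DD\M$ lies in degrees $[-\delta(\M),0]$. The module $H^{-j}(\DD\M)$ has defect at most $j$, and its singular support is contained in $\Ss(\M)$. In particular, if $\delta(\M)\leq i$, then $\DD(\M[i])$ lies in degrees $\geq 0$.
\item[(F3)] The functor $\pi_*$ preserves coherence and commutes with $\DD$. A good filtration on a module $\M$ on $W\times F$ induces a filtration on $\pi_*\M$, whose associated graded is $R\varpi_*L\rho^*\gr\M$, up to twisting $\gr\M$ by a line bundle. The resulting spectral sequence is $\cO_{T^*W}$-linear, and it converges to the graded modules of good filtrations on the $H^i(\pi_*\M)$. In particular, $\Ss(\pi_*\M)\subseteq\varpi\rho^{-1}\Ss(\M)$.
\end{enumerate}

\begin{lem}\label{lem:rank}
Let $\Lambda\subseteq T^*(W\times F)$ be closed, with coisotropic components and defect at most $\delta$. Then $\varpi\rho^{-1}(\Lambda)$ has defect at most $\delta$.
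\end{lem}

\begin{proof}
Let $\omega$ be the symplectic form. On the smooth locus of a coisotropic variety of defect $\delta'$ it has rank $2\delta'$. So $\omega^{\delta+1}$ vanishes on a resolution of each component of $\Lambda$. A map from a smooth connected variety to $\Lambda$ lifts to one of these resolutions after a dominant base change. Hence $\omega^{\delta+1}$ pulls back to zero along any such map.

Now $\rho^*\omega=\varpi^*\omega_W$. By generic smoothness, $\omega_W$ has rank at most $2\delta$ at the generic points of $\varpi\rho^{-1}(\Lambda)$. Finally, a subspace of a symplectic space of dimension $2n$ on which the form has rank at most $2\delta$ has dimension at most $n+\delta$.
\end{proof}

\ssec{A lower bound for direct images}

Fix a closed point $\eta\in T^*W$. For a coherent module $\M$ on $W\times F$, put
$$
F_\eta(\M):=\{z\in F \mid \rho(\eta,z)\in\Ss(\M)\}.
$$
The next statement is an algebraic form of the direct image theorem of \cite{SKK}. For constructible sheaves, compare \cite[Theorem 20.1.3]{AGKRRV}. We include a proof, since we need it for unbounded non-holonomic complexes.

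\begin{prop}\label{prop:finite}
Let $\F\in\Dmod(W\times F)$. Suppose that $F_\eta(\M)$ is finite for every coherent submodule $\M$ of every $H^i(\F)$, and nonempty for at least one of them. Then $\eta\in\Ss(\pi_*\F)$.
\end{prop}

\begin{proof}
Call a module on $W$ \emph{negligible} if its singular support does not contain $\eta$. Such modules form a Serre subcategory closed under direct sums. In the first three steps, $\M$ is any coherent module with $F_\eta(\M)$ finite.

\medskip
\emph{Step 1: $H^i(\pi_*\M)$ is negligible for $i>0$.} The proper map $\rho^{-1}\Ss(\M)\to T^*W$ is finite over a neighbourhood of $\eta$. Over this neighbourhood, $R\varpi_*L\rho^*\gr\M$ lies in degrees $\leq0$. Now apply (F3).

\medskip
\emph{Step 2: $H^i(\pi_*\M)$ is negligible for $i<0$.} Put $\M_j=H^{-j}(\DD\M)$. The complex $\DD\pi_*\M\simeq\pi_*\DD\M$ is an iterated extension of the objects $H^{-k}(\pi_*\M_j)[j+k]$. Those with $k<0$ are negligible, by Step 1 applied to $\M_j$. Those with $k\geq0$ have defect at most $j$, by (F2) and Lemma \ref{lem:rank}, so their duals lie in degrees $\geq0$. Dualizing gives the claim.

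\medskip
\emph{Step 3: if $F_\eta(\M)\neq\emptyset$, then $H^0(\pi_*\M)$ is not negligible.} Consider the components of $\Ss(\M)$ that meet $\rho(\{\eta\}\times F)$, and let $\delta$ be their largest defect. Replace $T^*W$ by a neighbourhood of $\eta$ over which $R:=\rho^{-1}\Ss(\M)$ is finite and meets no other component. By Lemma \ref{lem:rank}, we have $\dim R\leq e:=\dim W+\delta$.

The image of $\rho$ is locally defined by $n=\dim F$ equations, and a component of defect $\delta$ has dimension $e+n$. Intersecting such a component with the image of $\rho$, we find an $e$-dimensional component $C$ of $R$ that meets $\{\eta\}\times F$.

At the generic point of any $e$-dimensional component of $R$, the complex $L\rho^*\gr\M$ is a Koszul complex on $n$ elements with homology of finite length. By \cite[Chapter IV]{Ser}, its Euler characteristic is nonnegative, and it is positive if $\gr\M$ has local dimension $n$. The latter holds for $C$. Hence $R\varpi_*L\rho^*\gr\M$ has positive Euler characteristic at the generic point of $\varpi(C)$.

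By (F3), this point belongs to the closed set $\Ss(\pi_*\M)$. So $\eta\in\Ss(\pi_*\M)$, and the claim follows from Steps 1 and 2.

\medskip
\emph{Step 4.} Work modulo negligible modules. Steps 1 and 2 pass to filtered unions. Thus $\pi_*$ is t-exact on subquotients of the modules $H^i(\F)$. As $\pi_*$ has finite cohomological amplitude, we obtain $H^i(\pi_*\F)\simeq H^0\pi_*H^i(\F)$. This contains $H^0(\pi_*\M)$ for every coherent $\M\subseteq H^i(\F)$, and we conclude by Step 3.
\end{proof}

\ssec{Finite Whittaker averaging}

Let $H$ be a connected reductive group. Let $B'\subseteq H$ be a Borel subgroup and $\chi$ a character of $\Lie B'$. Let $N'\subseteq H$ be any maximal unipotent subgroup and $\psi$ a nondegenerate character of $N'$.

Versions of the next result appear in \cite{FR} and \cite{DF}, where they are deduced from theorems of Losev, and in \cite{Tay} for Betti sheaves. We need it for non-holonomic modules with parameters.

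\begin{prop}\label{prop:whit}
Let $E$ be an $H$-torsor over a smooth algebraic stack, and let $\G\in\Dmod(E)$ be $(B',\chi)$-equivariant. Suppose that the moment map sends $\Ss(\G)$ into the irregular locus of $(\Lie H)^*$. Then $\Av^{N',\psi}(\G)\simeq0$.
\end{prop}

\begin{proof}
If $N'$ is not opposite to $B'$, then $\psi$ is nontrivial on $N'\cap B'$ and the average is zero. So assume that they are opposite.

The statement is local on the base, and averaging is continuous and of finite amplitude. We may thus assume that $E=W:=H\times Y$ with $Y$ smooth, connected and affine, and that $\G$ is a coherent module. We view $\G$ as a twisted module on $\B\times Y$, where $\B=H/B'$. Let $\mu:T^*\B\to(\Lie H)^*$ be the moment map. The hypothesis says that $\mu$ is irregular on the $T^*\B$-component of every covector in $\Ss(\G)$.

\medskip
\emph{Step 1: a proper model of the averaging.} Let $\D'$ be the sheaf of differential operators on $\B$ with the twist opposite to that of $\G$. Put
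$$
\W:=\D'/\D'\{w-\psi(w)\mid w\in\Lie N'\}.
$$
On the open $N'$-orbit $\B^\circ\simeq N'$, this is the exponential module of $\psi$. A nondegenerate character is nontrivial on the stabilizer of every point outside $\B^\circ$. So any module that is equivariant against such a character is the $*$-extension of its restriction to $\B^\circ$; this is the cleanness used in \cite{BBM}. It applies to $\W$ and to $\DD\W$.

The map
$$
W\times\B\longrightarrow\B\times(\B\times Y),\qquad (h,y,b)\mapsto(b,hb,y)
$$
is smooth, and the two twists cancel on its source. Let $\W\tbox\G$ be the pullback of $\W\boxtimes\G$, and put $\Phi(\G):=\pi_*(\W\tbox\G)$. Up to a shift and the sign of $\psi$, this is the average of $\G$. It has three properties.
\begin{enumerate}
\item[(i)] $\Phi(\G)$ lies in degrees $\leq0$, because it is a pushforward along the affine map $W\times\B^\circ\to W$.
\item[(ii)] $\DD\Phi(\G)\simeq\Phi'(\DD\G)$, where $\Phi'$ is the analogous functor for $(-\chi,-\psi)$.
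\item[(iii)] The cohomology modules of $\Phi(\G)$ have defect at most $\delta(\G)$, by Lemma \ref{lem:rank}.
\end{enumerate}

\medskip
\emph{Step 2: a minimal counterexample.} Suppose that $\Phi(\G)\neq0$, and choose such a $\G$ with $\delta=\delta(\G)$ minimal, allowing all $\chi$ and $\psi$. The modules $H^{-j}(\DD\G)$ satisfy the hypothesis of the proposition. By (F2) and minimality, $\Phi'$ kills them for $j<\delta$. Hence
$$
\DD\Phi(\G)\simeq\Phi'(H^{-\delta}\DD\G)[\delta].
$$
By (i) and (iii), this complex lies in degrees $\leq-\delta$, and its cohomology modules have defect at most $\delta$. By (F2), its dual $\Phi(\G)$ lies in degrees $\geq0$. So $\Phi(\G)$ is a nonzero module. Its dual lies in degrees $\leq-\delta$, so (F2) and (iii) show that its defect is exactly $\delta$.

\medskip
\emph{Step 3: deforming the character.} Let $\lambda$ be a central variable of filtration degree one, and put
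$$
\W_\lambda:=\D'[\lambda]/\D'[\lambda]\{w-\lambda\psi(w)\mid w\in\Lie N'\},
\qquad
\Phi_\lambda:=\pi_*(\W_\lambda\tbox\G).
$$
The kernel of $\lambda-1$ on $\W_\lambda$ is equivariant against a nondegenerate character, and it vanishes on $\B^\circ$. So it is zero, and we get an exact triangle
\begin{equation}\label{eq:triangle}
\Phi_\lambda\xrightarrow{\;\lambda-1\;}\Phi_\lambda\longrightarrow\Phi(\G).
\end{equation}

The module $\gr\W_\lambda$ is supported on the pairs $(\zeta,\lambda)$ with $\mu(\zeta)|_{\Lie N'}=\lambda\psi$. Filter $\Phi_\lambda$ as in (F3). Its associated graded has coherent cohomology on $T^*W\times\bbA^1$. A point of the support comes from a pair $(\zeta,\lambda)$ as above and an element $h\in H$, such that $-h\zeta$ is the $T^*\B$-component of a covector in $\Ss(\G)$.

If $\lambda\neq0$, then $\mu(\zeta)$ is regular by Kostant's theorem \cite{Kos}, contrary to the hypothesis. So $\lambda$ acts nilpotently on the graded modules $\gr H^i(\Phi_\lambda)$. It follows that each $H^i(\Phi_\lambda)$ is coherent over $\D_W$, and that its filtration is good.

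The set $L=\{\zeta\mid\mu(\zeta)|_{\Lie N'}=0\}$ is the union of the conormal bundles of the Schubert cells, so it is Lagrangian. The singular support of $H^i(\Phi_\lambda)$ lies in $\varpi\rho^{-1}(\Lambda)$, where $\Lambda$ is the smooth pullback of $L\times\Ss(\G)$. By Lemma \ref{lem:rank}, the modules $H^i(\Phi_\lambda)$ have defect at most $\delta$.

On such modules, the characteristic cycle in dimension $\dim W+\delta$ is additive. By \eqref{eq:triangle}, this cycle vanishes for the module $\Phi(\G)$. So $\Phi(\G)$ has defect less than $\delta$, contradicting Step 2.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:proofC}

We first prove (b)$\Leftrightarrow$(c) for objects that are equivariant under the Iwahori subgroup. The general case will follow from Lemmas \ref{lem:unr} and \ref{lem:hw}.

\ssec{Averaging along a Schubert cell}

\sssec{}

Fix a point $x$ and $\chi\in\mathfrak t^*$. Let $\F\in\Dmod(\Bun_{I^+})$ be equivariant for $T=I/I^+$ against $\chi$; we say that $\F$ is \emph{$\chi$-equivariant}. On a $T$-stable quasi-compact open substack, each $H^i(\F)$ is the union of its coherent submodules \cite{DG-fin}. We call these the \emph{coherent pieces} of $\F$; the open substack is always taken large enough for the construction at hand.

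A coherent piece is again $\chi$-equivariant. So its singular support is the preimage of a closed set of covectors on $\Bun_I$.

\sssec{}\label{sssec:constr}

Let $J$ be a pro-unipotent level and $\phi$ a character of $J$ that is trivial on $J\cap I=J\cap I^+$. The orbit $O=J/(J\cap I)$ in $\Fl:=G(\KK)/I$ is an affine space. It lifts to $G(\KK)/I^+$, and $\phi$ descends to a function on it. Its closure $\overline O$ is projective. Choose a projective resolution $F\to\overline O$ that is an isomorphism over $O$.

Choose a congruence subgroup $K'\subseteq J$ contained in $gI^+g^{-1}$ for all $gI\in\overline O$. Let $V$ be a smooth connected affine scheme with a map to $\Bun_\infty$ such that $V\to\Bun_{K'}$ is smooth. Put $W=V\times\bbA^1$, with coordinate $u$ on $\bbA^1$. We have maps
$$
\Bun_{I^+}\xleftarrow{\;a\;}V\times O\xrightarrow{\;\iota\;}W\times F,
\qquad a(v,z)=vz,\quad \iota(v,z)=(v,\phi(z),z).
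$$
The map $a$ is smooth and $\iota$ is an affine locally closed embedding, so $\iota_*a^*$ is t-exact. Put
$$
\N:=\pi_*\iota_*a^*\F\in\Dmod(V\times\bbA^1).
$$
View $\N$ as a complex of $\kk[\partial_u]$-modules. Up to a shift and a sign, its fiber at a geometric point $\partial_u=\lambda$ is the pullback of $\Av^{J,\lambda\phi}(\F)$ to $V$.

\begin{lem}\label{lem:hecke}
Let $\M$ be a coherent piece of $\F$. Then $\iota_*a^*\M$ is coherent. For any covector in its singular support at a point $(v,u,z)$, the component along $V$ is the pullback of a Higgs field that lies in $\Ss(\M)$ at the point $vz\in\Bun_I$.
\end{lem}

\begin{proof}
Work on an open subset $F'\subseteq F$ on which the map to $\Fl$ lifts to $G(\KK)/I^+$. This lift defines a map
$$
V\times\bbA^1\times F'\longrightarrow\Bun_{I^+}\times\bbA^1\times F',
$$
which is smooth by the choice of $K'$. Over $O\cap F'$, the chosen lift differs from the lift of $O$ by a map to $T$. Use $\chi$-equivariance and the projection formula. They show that $\iota_*a^*\M$ is the pullback of $\M\boxtimes\W$ along the displayed map, where $\W$ is the $*$-extension of a rank one connection on the graph of $\phi$ over $O\cap F'$. Since $\W$ is holonomic, both claims follow.
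\end{proof}

\ssec{Irregular objects are not generic}

\begin{prop}\label{prop:one}
A $\chi$-equivariant irregular object $\F$ is not generic at $x$.
\end{prop}

\begin{proof}
The hypothesis is stable under extension of scalars, so it suffices to treat data $(J,\psi)$ defined over $\kk$. Write $J=gI^+g^{-1}$ with $g\in G_{\ad}(\KK)$ carrying $\psi_0$ to $\psi$. Put $\cP=gG(\OO)g^{-1}$. Let $\cP^+$ be its pro-unipotent radical and $H=\cP/\cP^+$. Then
$$
\Av^{J,\psi}(\F)\simeq\Av^{N',\psi}(\G),\qquad \G:=\Av^{\cP^+}(\F),\quad N':=J/\cP^+ .
$$
The object $\G$ lives on the $H$-torsor $\Bun_{\cP^+}\to\Bun_\cP$. The image $B'$ of $\cP\cap I$ in $H$ is a Borel subgroup, and $\G$ is $B'$-equivariant against the character induced by $\chi$.

Apply Section \ref{sssec:constr} to the level $\cP^+$ with $\phi=0$. By Lemma \ref{lem:hecke} and (F3), every covector in $\Ss(\G)$ has the same underlying Higgs field as some covector in $\Ss(\F)$. So $\G$ is irregular.

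Identify $H$ with $G$ by means of $g$. The moment map then sends a Higgs field $\xi$ to the value at $t=0$ of
$$
t\,\on{Ad}_g^{-1}(\xi_x)/dt\in\g[\![t]\!].
$$
If $\xi$ is irregular, so is this value, because the irregular locus of $\g$ is closed. Now Proposition \ref{prop:whit} gives $\Av^{N',\psi}(\G)\simeq0$.
\end{proof}

\ssec{Non-generic objects are irregular}

\begin{prop}\label{prop:two}
Let $\F$ be $\chi$-equivariant. If $\Ss(\F)$ contains a generically regular Higgs field, then $\F$ is generic at $x$.
\end{prop}

\begin{proof}
Choose a $\kk$-point $\E$ of $\Bun_\infty$ and a generically regular Higgs field $\xi$ on $\E$ that belongs to $\Ss(\F)$.

\medskip
\emph{Step 1: the datum.} As $\xi_x$ vanishes on $\Lie I$, the element $t\xi_x/dt$ lies in $\g[\![t]\!]$. It is regular over $\KK$. Let $f\in\g$ be the principal nilpotent that represents $d\psi_0$. The Kostant slice through $f$ is contained in $f+\Lie B$, and it has an $\OO$-point $\kappa$ with the same invariants as $t\xi_x/dt$ \cite{Kos}.

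The transporter from $t\xi_x/dt$ to $\kappa$ is a torsor under a regular centralizer in $G_{\ad}$. This centralizer is connected and commutative, and $\KK$ is a $C_1$ field, so the torsor is trivial. The functional $\kappa\,dt/t$ restricts to $d\psi_0$ on $\Lie I^+$. Hence there is a datum $(J,\psi)$ with
\begin{equation}\label{eq:datum}
\xi_x|_{\Lie J}=d\psi .
\end{equation}

\medskip
\emph{Step 2: a minimal orbit.} Let $\Sigma\subseteq\Fl$ be the set of closed points $z$ such that $\xi$ is a covector at $\E z\in\Bun_I$ and belongs to $\Ss(\F)$ there. Define $\Sigma(\M)\subseteq\Sigma$ in the same way for a coherent piece $\M$. The set $\Sigma$ contains the base point.

Choose a $J$-orbit $O\subset\Fl$ that meets $\Sigma$ and has the smallest possible dimension. Translate $\E$ and conjugate $(J,\psi)$ accordingly, so that the base point $z_0$ lies in $O\cap\Sigma$. Then \eqref{eq:datum} still holds, and it shows that $\psi$ is trivial on the connected group $J\cap I$.

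Let $\M$ be a coherent piece. The set $\Sigma(\M)\cap\overline O$ is closed in $\overline O$, since it is the preimage of $\Ss(\M)$ in the closed locus where $\xi$ is a covector. By minimality, it is contained in $O$. It is thus both projective and affine, and so it is finite.

\medskip
\emph{Step 3: the direct image.} Apply Section \ref{sssec:constr} with $\phi=\psi$, choosing $V$ so that some $v\in V$ maps to $\E$. Consider the covector
$$
\eta=(\xi,du)\in T^*_{(v,0)}(V\times\bbA^1).
$$
Pullback of covectors along $V\to\Bun_{K'}$ is injective. So Lemma \ref{lem:hecke} shows that $F_\eta(\iota_*a^*\M)$ lies over $\Sigma(\M)\cap\overline O$. By Step 2 it is finite, because $F\to\overline O$ is an isomorphism over $O$.

Choose $\M$ with $z_0\in\Sigma(\M)$. By \eqref{eq:datum}, the pullback of $\xi$ along $a$ at $(v,z_0)$ is $(\xi,d\phi)$. This is also the pullback of $\rho(\eta,z_0)$ along $\iota$. Near this point $\iota$ is a closed embedding, so $z_0\in F_\eta(\iota_*a^*\M)$.

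Every coherent submodule of $H^i(\iota_*a^*\F)$ is contained in some $\iota_*a^*\M$. Hence Proposition \ref{prop:finite} applies, and it gives $\eta\in\Ss(\N)$.

\medskip
\emph{Step 4.} The symbol of $\partial_u$ does not vanish at $\eta$. Therefore $\partial_u$ does not act locally nilpotently on the cohomology of $\N$; that is, $\N[\partial_u^{-1}]\neq0$. So $\N$ has a nonzero fiber at some geometric point $\lambda\neq0$, which means that $\Av^{J,\lambda\psi}(\F)\neq0$ for some $\lambda\neq0$. As $(J,\lambda\psi)$ is an Iwahori--Whittaker datum, $\F$ is generic.
\end{proof}

\ssec{Completion of the proof}

\sssec{}

Let $y$ be unramified. The pullback of $\F\in\Dmod(\Bun_{G,D})$ to level $I^+$ at $y$ is $0$-equivariant. Propositions \ref{prop:one} and \ref{prop:two} show that $\F$ is irregular if and only if it is not generic at $y$. By Lemma \ref{lem:unr}, the latter means that $\F$ is anti-tempered at $y$. This proves (a)$\Leftrightarrow$(b) for every $D$. It also proves (b)$\Leftrightarrow$(c) when $x$ is unramified.

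\sssec{}

Now let $x$ be tame. For a geometric point $(g,\chi)$ of $G\times\mathfrak t^*$, put $\F_{g,\chi}:=\Av^{B,\chi}(g^{-1}\F)$, using the action of $G$ at $x$.

Each of the conditions (a) and (c) says that $\F$ is killed by certain continuous functors. For (a), the functor is the fiber of $\on{id}\to\unitat\star-$ at $y$. Both conditions are stable under extension of scalars and under translation by $G$. By Lemma \ref{lem:hw}, each of them holds for $\F$ if and only if it holds for all $\F_{g,\chi}$.

The object $\F_{g,\chi}$ descends to a $\chi$-equivariant object on $\Bun_{I^+}$. For it, (c) is equivalent to (b) by Propositions \ref{prop:one} and \ref{prop:two}, and (b) is equivalent to (a) by the previous paragraph. Hence (a) and (c) are equivalent for $\F$. This proves Theorem \ref{thm:C}. \qed

\sssec{}

It remains to deduce Corollary \ref{cor:D}. Part (1) follows from Theorem \ref{thm:C} and Section \ref{sssec:recall}(1).

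For part (2), a $*$-generated object is tempered at $y$ by Theorem \ref{thm:B}. If it is also anti-tempered at $y$, it is orthogonal to itself and hence zero. So a nonzero $*$-generated object fails condition (a) of Theorem \ref{thm:C}, and therefore fails (b) and (c). \qed

\end{document}
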